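# The weak Banach–Mazur distance can be polynomially larger than √n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $n$-dimensional normed spaces at weak Banach–Mazur distance at least $n^{5/8}$, up to logarithmic factors. This disproves the conjectured bound of order $\sqrt n$. It also answers negatively a question of Aubrun, Lami, Palazuelos, Szarek and Winter on the ratio of the projective and injective tensor norms. In the other direction, we show that the weak distance is always at most $n^{11/16}$, up to logarithmic factors, improving Rudelson's exponent $13/14$.

## 1. Introduction

All spaces are real and finite-dimensional. We write $a\lesssim b$ if $a\le M(\log n)^M b$ for an absolute constant $M$. We may and do assume that $n$ is large.

For normed spaces $E,F$ and an operator $R$ on $E$, put
$$w_F(R)=\inf\Big\{\sum_i\|S_i\|\|T_i\| : R=\sum_i S_iT_i,\quad T_i:E\to F,\ S_i:F\to E\Big\}.$$
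This is a norm, and $w_F(R)=w_{F^*}(R^*)$. Tomczak-Jaegermann's *weak distance* [12] is
$$d_w(E,F)=\max\{w_F(I_E),\,w_E(I_F)\}.$$
Let $D_w(n)$ be its supremum over pairs of $n$-dimensional spaces.

Let $\rho(X,Y)$ be the largest ratio of the projective to the injective norm on $X\otimes Y$. Following [1], let $r(n,n)$ be its infimum over $n$-dimensional $X,Y$. By trace duality,
$$\rho(E^*,F)=\max\{\operatorname{tr}(ST):\|T:E\to F\|\le1,\ \|S:F\to E\|\le1\}.$$
Taking traces in a decomposition of $I_E$ gives
$$\dim E\le \rho(E^*,F)\,w_F(I_E).\tag{1}$$

**Previous results.** Rudelson [10] proved $D_w(n)=O(n^{13/14}\log^{15/7}n)$. This is still the bound recorded in the November 2026 survey of Lassak and Szarek [6, §9.2]. The order of $D_w(n)$ was conjectured to be $\sqrt n$ ([12, 10]; see [1, §I]).

Aubrun, Lami, Palazuelos, Szarek and Winter [1] proved $n^{1/6}\lesssim r(n,n)\le\sqrt n$. They asked whether the exponent $1/6$ can be raised to $1/2$, and showed that it can when $X=Y$. The exponent is also at least $1/2$ for all pairs of $\ell_p^n$ spaces; see [8]. I know of no earlier example that beats the exponent $1/2$ in either problem.

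**New results.**

**Theorem A.** *There are $n$-dimensional normed spaces $E,F$ with $\rho(E^*,F)\lesssim n^{3/8}$. Consequently $d_w(E,F)\gtrsim n^{5/8}$.*

**Theorem B.** *All $n$-dimensional normed spaces $E,F$ satisfy $d_w(E,F)\lesssim n^{11/16}$. Consequently $\rho(E^*,F)\gtrsim n^{5/16}$.*

In both theorems the second statement follows from (1). The ranges for the exponents become:

| | previously | this paper |
|---|---|---|
| $D_w(n)$ | $[1/2,\ 13/14]$ | $[5/8,\ 11/16]$ |
| $r(n,n)$ | $[1/6,\ 1/2]$ | $[5/16,\ 3/8]$ |

Theorem A settles both $\sqrt n$ questions. The exact exponents remain undetermined.

**The method.** Van Dobben de Bruyn [4] studies tensor products of cones by analogy with tensor norms. He separates the projective from the injective cone in three steps [4, §§6.2, 7.1, 7.3]. Separable maps are those that factor through a simplex cone. John's decomposition of the identity supplies a spanning family of contact points. A trace count then finishes the argument.

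Lemmas 3–6 also use John's decomposition and a trace count, with $\ell_1^k$ in a role like that of the simplex cone.

Theorem A has a parallel in a principle of [4, §§3.2, 4.2, 6.4]: retracts respect both tensor products, but quotients do not. We attach a low-dimensional random label to each vertex of a convex body. The original body remains a quotient, but the labels obstruct the lifting of operators.

The random polytopes are in the style of Gluskin [5], and the Gaussian factorizations follow Benyamini and Gordon [3]. The plan of combining $\ell_1$, $\ell_2$ and $\ell_\infty$ factorizations comes from [10, 11, 1].

**Notation.** We write $|\cdot|$ for the Euclidean norm, $P_H$ for the orthogonal projection onto $H$, and $x\otimes f$ for the operator $z\mapsto f(z)x$. For a random vector $Z$, put $\|Z\|_{L_2(E)}=(\mathbb E\|Z\|_E^2)^{1/2}$.

## 2. Proof of Theorem A

### 2.1 The spaces

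Put
$$\delta=n^{-1/8},\qquad d=\lceil n^{3/4}\rceil,\qquad N=n^3.$$
Split $\mathbb R^n=U\oplus V$ into coordinate subspaces with $\dim V=d$. Let $\varepsilon$ be uniform on $\{\pm1\}^n$, and write $\varepsilon_H=P_H\varepsilon$.

For $j\le N$, choose mutually independent vectors $u_j,v_j,y_j$ distributed as $\varepsilon_U/\sqrt n$, $\varepsilon_V/\sqrt d$ and $\varepsilon/\sqrt n$, respectively. Then $|u_j|\le1$ and $|v_j|=|y_j|=1$. Define the unit balls
$$B_E=\operatorname{conv}\big(\{\pm(u_j+v_j)\}_{j\le N}\cup\{u\in U:|u|\le\delta\}\big),\qquad B_F=\operatorname{conv}\{\pm y_j\}_{j\le N}.$$
The dual norms are
$$\|f\|_{E^*}=\max\Big\{\delta|P_Uf|,\ \max_j|\langle f,u_j+v_j\rangle|\Big\},\qquad \|f\|_{F^*}=\max_j|\langle f,y_j\rangle|.$$

**Lemma 1.** *With probability tending to one, each of the families $(u_j+v_j)$ and $(y_j)$ spans $\mathbb R^n$, and the following hold.*

*(a) For $i\ne j$, $|\langle u_i,u_j\rangle|\lesssim n^{-1/2}$ and $|\langle v_i,v_j\rangle|\lesssim d^{-1/2}\le\delta^3$.*

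*(b) Writing $Y\alpha=\sum_i\alpha_iy_i$, every $\alpha\in\mathbb R^N$ satisfies*
$$|Y\alpha|\lesssim|\alpha|+\|\alpha\|_1/\sqrt n,\qquad |\alpha|\lesssim|Y\alpha|+\|\alpha\|_1/\sqrt n.$$

*(c) All contractions $T:E\to F$ and $S:F\to E$ satisfy*
$$\|T\varepsilon_U\|_{L_2(F)}\le4\sqrt n,\qquad \|T\varepsilon_V\|_{L_2(F)}\le4\sqrt d,\qquad \|S\varepsilon\|_{L_2(E)}\le4\sqrt n.$$

*Proof.* Part (a) follows from Hoeffding's inequality and a union bound.

For (b), we use the restricted isometry property of random sign matrices [2]. With probability tending to one, $|\alpha|/2\le|Y\alpha|\le2|\alpha|$ for all $\alpha$ with at most $m=\lfloor cn/\log n\rfloor$ nonzero entries. Split a general $\alpha$ into pieces $\alpha^0,\alpha^1,\dots$ of $m$ coordinates each, in decreasing order of modulus. Then $\sum_{l\ge1}|\alpha^l|\le\|\alpha\|_1/\sqrt m$. Both inequalities now follow from the triangle inequality.

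For (c), fix an $n$-dimensional normed space $X$. Let $z$ be distributed as $u_1+v_1$ or as $y_1$, and let $z_1,\dots,z_N$ be independent copies. Define a norm on operators $T:\mathbb R^n\to X$ by $[T]=\|Tz\|_{L_2(X)}$.

The vector $Tz$ is a Rademacher sum of $n$ vectors, each of norm at most $[T]$. Hence $\|Tz\|\le n[T]$ always. By the Kahane and Paley–Zygmund inequalities, $\mathbb P(\|Tz\|\ge[T]/2)\ge c$ for an absolute $c>0$.

The unit sphere of $[\cdot]$ has a $1/(4n)$-net with at most $(9n)^{n^2}$ points. Outside an event of probability at most $(9n)^{n^2}(1-c)^N=o(1)$, every $T$ in the net has $\max_j\|Tz_j\|\ge1/2$. Approximating by the net then gives
$$[T]\le4\max_j\|Tz_j\|\qquad\text{for all }T.$$

With $X=\ell_2^n$, this shows that both families span. The two families are independent, so we may condition on either one and apply the result to the other, with $X=F$ or $X=E$. Finally, Jensen's inequality separates the $U$ and $V$ components. ∎

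Fix vectors as in Lemma 1. From now on only $\varepsilon$ is random. The subgaussian maximal inequality gives
$$\Big\|\max_{j\le N}|\langle\varepsilon,x_j\rangle|\Big\|_{L_2}\lesssim\max_j|x_j|.$$
Applied to the dual norms above, it yields, for $n\times n$ matrices $B$ and $R$,
$$\|B^{\mathsf T}\varepsilon\|_{L_2(F^*)}\lesssim\|B:F\to\ell_2^n\|,\tag{2}$$
$$\|R^{\mathsf T}\varepsilon\|_{L_2(E^*)}\lesssim\max_j|Rv_j|\qquad\text{if }R|_U=0.\tag{3}$$

Let $H\subset\mathbb R^n$ be a subspace with the Euclidean norm, and let $A:H\to F$. For $B:F\to H$ we have $\operatorname{tr}(BA)=\mathbb E\langle A\varepsilon_H,B^{\mathsf T}\varepsilon\rangle$. So (2) and trace duality bound the nuclear norm of $A$:
$$\nu(A)\lesssim\|A\varepsilon_H\|_{L_2(F)}.\tag{4}$$

The labels $v_j$ allow us to replace any functional in $U$ by one in $V$, with small error.

**Lemma 2.** *For every $a\in U$ there is $\psi\in V$ such that*
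$$\|a-\psi\|_{E^*}\lesssim\delta|a|,\qquad |\langle\psi,v_j\rangle|\lesssim|\langle a,u_j\rangle|+\delta^2|a|\quad\text{for all }j.$$

*Proof.* Assume $|a|=1$, and let $J=\{j:|\langle a,u_j\rangle|>\delta\}$. By Lemma 1(a), the Gram matrix of any family of at most $n^{1/3}$ of the $u_j$ has norm at most 2. Over such a family, $\sum\langle a,u_j\rangle^2\le2$. Since $2\delta^{-2}+1\le n^{1/3}$, it follows that $|J|\le2\delta^{-2}$. By Cauchy–Schwarz, $\sum_{j\in J}|\langle a,u_j\rangle|\le2/\delta$.

Put $\psi=\sum_{j\in J}\langle a,u_j\rangle v_j$. Lemma 1(a) gives, for every $j$,
$$\big|\langle\psi,v_j\rangle-\mathbf 1_J(j)\langle a,u_j\rangle\big|\lesssim\delta^{-1}\delta^3=\delta^2.$$
This proves the second assertion. It also gives $|\langle a-\psi,u_j+v_j\rangle|\lesssim\delta$ for all $j$. Since $|P_U(a-\psi)|=1$, the first assertion follows. ∎

### 2.2 The trace estimate

Let $T:E\to F$ and $S:F\to E$ be contractions. We show that $|\operatorname{tr}(ST)|\lesssim n^{3/8}$.

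**Step 1: the label space.** By Lemma 1(c), and (3) with $R=P_V$,
$$|\operatorname{tr}(STP_V)|=|\mathbb E\langle ST\varepsilon_V,\varepsilon_V\rangle|\le\|T\varepsilon_V\|_{L_2(F)}\|\varepsilon_V\|_{L_2(E^*)}\lesssim\sqrt d\lesssim n^{3/8}.$$

**Step 2: a representation of $T$ on $U$.** Let $A=T|_U$, where $U$ has the Euclidean norm. Then $\|A\|\le1/\delta$. By (4) and Lemma 1(c), $\nu(A)\lesssim\sqrt n$. Since $B_F=\operatorname{conv}\{\pm y_i\}$, we can write
$$TP_U=\sum_{i\le N}y_i\otimes a_i,\qquad a_i\in U,\qquad \sum_i|a_i|\lesssim\sqrt n.\tag{5}$$

By (2), the Hilbert–Schmidt norm of $A$ satisfies
$$\|A\|_{HS}=\|A^{\mathsf T}\varepsilon\|_{L_2(\ell_2^n)}\le\delta^{-1}\|\varepsilon\|_{L_2(F^*)}\lesssim\delta^{-1}.$$
Apply the second inequality of Lemma 1(b) to $\alpha_i=\langle a_i,\varepsilon\rangle$ and take $L_2$ norms. This gives
$$\Big(\sum_i|a_i|^2\Big)^{1/2}\lesssim\|A\|_{HS}+n^{-1/2}\sum_i|a_i|\lesssim\delta^{-1}.\tag{6}$$

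**Step 3: exceptional directions.** Discard the indices with $a_i=0$. The positive operators $\sum a_i\otimes a_i$ and $\sum|a_i|^{-1}a_i\otimes a_i$ on $U$ have traces $\lesssim\delta^{-2}$ and $\lesssim\sqrt n$, respectively. Let $H\subset U$ be spanned by the top $\lfloor\sqrt n\rfloor$ eigenvectors of each, and put $H'=U\ominus H$.

For $x\in H'$ with $|x|\le1$, each quadratic form is at most its trace divided by $\sqrt n=\delta^{-4}$. Using Cauchy–Schwarz and (5) for the second form, we obtain
$$\sum_i\langle a_i,x\rangle^2\lesssim\delta^2,\qquad \sum_i|\langle a_i,x\rangle|\lesssim n^{1/4}.\tag{7}$$

Since $|P_Uz|\le\|z\|_E$ for all $z$, the map $P_HS$ is a contraction from $F$ to the Euclidean space $H$. By (4),
$$|\operatorname{tr}(STP_H)|\le\nu(A|_H)\lesssim\delta^{-1}\sqrt{\dim H}\lesssim n^{3/8}.$$

**Step 4: the remaining directions.** Put $a_i'=P_{H'}a_i$, and let $\psi_i\in V$ be given by Lemma 2 for $a_i'$. With $R=\sum_iy_i\otimes\psi_i$,
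$$\operatorname{tr}(STP_{H'})=\sum_i\langle a_i'-\psi_i,Sy_i\rangle+\operatorname{tr}(SR).$$
The sum has modulus $\lesssim\delta\sum|a_i|\lesssim n^{3/8}$.

Fix $j$. Then $Rv_j=Y\beta$, where $\beta_i=\langle\psi_i,v_j\rangle$. By Lemma 2,
$$|\beta_i|\lesssim|\langle a_i,P_{H'}u_j\rangle|+\delta^2|a_i|.$$
By (5)–(7),
$$|\beta|\lesssim\delta+\delta^2\delta^{-1}\lesssim\delta,\qquad \|\beta\|_1\lesssim n^{1/4}+\delta^2\sqrt n\lesssim n^{1/4}.$$
Lemma 1(b) therefore gives $|Rv_j|\lesssim\delta+n^{-1/4}\lesssim\delta$.

Since $R|_U=0$, inequality (3) and Lemma 1(c) give
$$|\operatorname{tr}(SR)|=|\mathbb E\langle S\varepsilon,R^{\mathsf T}\varepsilon\rangle|\lesssim\sqrt n\,\delta=n^{3/8}.$$
As $I=P_V+P_H+P_{H'}$, Theorem A follows. ∎

## 3. Proof of Theorem B

Now let $E,F$ be arbitrary $n$-dimensional spaces. Put
$$\Lambda=n^{5/16},\qquad D=n/\Lambda=n^{11/16}.$$
By symmetry it suffices to prove $w_F(I_E)\lesssim D$. We split $I_E$ into three operators, which pass to $F$ through $\ell_1^k$, through $\ell_\infty^k$, and through a Euclidean space.

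Some definitions below contain the symbol $\lesssim$. They are used a bounded number of times, so all constants remain absolute.

### 3.1 Standard tools

For $A:\ell_2^m\to E$, let $\ell(A)=\|Ag\|_{L_2(E)}$, where $g$ is a standard Gaussian vector. Then $\|A\|\le\ell(A)$ and $\ell(AC)\le\ell(A)\|C\|_{\rm op}$, where $\|\cdot\|_{\rm op}$ is the Euclidean operator norm. We use the following known results.

**(F1) John's decomposition** [13]. Identify $E$ with $\mathbb R^n$ so that the minimal-volume ellipsoid containing $B_E$ is the Euclidean ball. This is the *Löwner position*. Then $|x|\le\|x\|\le\sqrt n|x|$. Moreover, there is a symmetric, finitely supported random contact point $\theta$ with
$$|\theta|=\|\theta\|=1,\qquad n\,\mathbb E\,\theta\otimes\theta=I.$$

**(F2) Pisier's $K$-convexity bound, and the $\ell$-position of Figiel and Tomczak-Jaegermann** [9, Chapters 2–3]. For $B:E\to\ell_2^n$,
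$$\ell(B^*)\lesssim\max\{\operatorname{tr}(BA):\ell(A:\ell_2^n\to E)\le1\}.$$
Also, $E$ has a position in which both $\ell(\mathrm{id}:\ell_2^n\to E)$ and $\ell(\mathrm{id}:\ell_2^n\to E^*)$ are $\lesssim\sqrt n$.

**(F3) Chevet's inequality** [13, 7]. Let $B:X\to\ell_2^m$ and $A:\ell_2^h\to Z$, and let $G$ be a standard Gaussian $h\times m$ matrix. Then $(\mathbb E\|AGB\|^2)^{1/2}$ is at most an absolute constant times $\ell(A)\|B\|+\|A\|\ell(B^*)$.

**(F4) The matrix Chernoff inequality** [14]. For independent copies $\theta_i$ of $\theta$,
$$\mathbb E\Big\|\sum_{i\le m}\theta_i\otimes\theta_i\Big\|_{\rm op}\lesssim1+m/n.$$

**(F5) Symmetrization and contraction** [7, Chapters 4 and 6]. For independent copies $f_i$ of a bounded symmetric random vector $f\in E^*$,
$$\mathbb E\sup_{z\in B_E}\sum_{i\le k}|f_i(z)|\le k\sup_{z\in B_E}\mathbb E|f(z)|+2\,\mathbb E\Big\|\sum_{i\le k}f_i\Big\|_{E^*}.$$

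### 3.2 Contact points and factorization through $\ell_1^k$

For an operator $R$ on an $n$-dimensional space, define the normalized cost
$$c_k(R)=\frac kn\,w_{\ell_1^k}(R).$$

**Lemma 3 (trace count).** *If $R$ acts on $E$, and $R'$ acts on $F$ with $\operatorname{tr}R'\ge n/10$, then*
$$w_F(R)\le10\,\frac nk\,c_k(R)\,c_k(R').$$

*Proof.* Write $R'=\sum S_iT_i$ through $\ell_1^k$. The operator $\sum T_iS_i$ on $\ell_1^k$ has the same trace. Averaging its conjugates by signed permutations gives $(\operatorname{tr}R'/k)I$. Hence
$$w_F(I_{\ell_1^k})\le k\,w_{\ell_1^k}(R')/\operatorname{tr}R'\le10\,c_k(R').$$
Now use $w_F(R)\le w_{\ell_1^k}(R)\,w_F(I_{\ell_1^k})$. ∎

For the rest of this subsection, the space under discussion is in Löwner position. Write $\|\cdot\|_*$ for its dual norm, and put $\xi_s=\theta_1+\dots+\theta_s$. Thus $\mathbb E\,\xi_s\otimes\xi_s=(s/n)I$.

**Lemma 4.** *Let $C$ be an $n\times n$ matrix, viewed as a map $E\to\ell_2^n$, with $\|C\|_{\rm op}\le1$ and $\ell(C^*)\lesssim t$.*

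*(i) We have $c_k(C)\le k/\sqrt n+2\,\mathbb E\|C^{\mathsf T}\xi_k\|_*$. For $k\le n$, this is $\lesssim t+k/\sqrt n$.*

*(ii) If $x$ is a $B_E$-valued function of $\xi_s$, then*
$$c_k\big(n\,\mathbb E[x\otimes\xi_s]\,C\big)\lesssim t+t\sqrt{sk/n}+k\sqrt{s/n}.$$

*Proof.* Take $k$ independent copies $(x_i,f_i)$ of $(x,C^{\mathsf T}\xi_s)$. The operator $\sum x_i\otimes f_i$ factors through $\ell_1^k$, as the map $z\mapsto(f_i(z))_i$ followed by the contraction $e_i\mapsto x_i$. Its expectation is $k\,\mathbb E[x\otimes\xi_s]C$.

For $z\in B_E$ we have $|Cz|\le1$, so $\mathbb E|f_i(z)|\le\sqrt{s/n}$. By (F5),
$$c_k\big(n\,\mathbb E[x\otimes\xi_s]\,C\big)\le k\sqrt{s/n}+2\,\mathbb E\|C^{\mathsf T}\xi_{sk}\|_*.$$
Comparing random signs with Gaussians, and then using (F4), gives
$$\mathbb E\|C^{\mathsf T}\xi_m\|_*\le\sqrt{\pi/2}\;\ell(C^*)\,\mathbb E\Big\|\sum_{i\le m}\theta_i\otimes\theta_i\Big\|_{\rm op}^{1/2}\lesssim t\big(1+\sqrt{m/n}\big).$$
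This proves (ii). For (i), take $s=1$ and $x=\theta_1$. ∎

Fix parameters $t,\Delta\ge1$ and an integer $s\ge1$. We say that an operator $R$ has

- **type I** if $c_s(R)\lesssim\Delta+s/\sqrt n$, and $c_k(R)\lesssim t+k/\sqrt n$ for all $k\le n$;
- **type II** if $c_k(R)\lesssim\Delta^{-1}\big(t+t\sqrt{sk/n}+k\sqrt{s/n}\big)$ for all $k\le n$.

When $s=\Delta=1$, either type gives $c_k(R)\lesssim t+k/\sqrt n$ for $k\le n$.

A **$t$-block** of a space is an orthogonal projection $P$, in Löwner position, of rank at least $n/10$ and with $\ell(P^*)\lesssim t$. Here $P$ is viewed as a map into $\ell_2^n$.

**Lemma 5.** *If $F$ has a $t$-block, then for every $s,\Delta$ there is an operator on $F$ of type I or II with trace at least $n/10$.*

*Proof.* Let $P$ be the block. If $\mathbb E\|P\xi_s\|_*\le\Delta$, then $P$ has type I by Lemma 4(i).

Otherwise, choose $x=x(\xi_s)\in B_F$ with $\langle x,P\xi_s\rangle=\|P\xi_s\|_*$. The operator $(n/\Delta)\,\mathbb E[x\otimes\xi_s]P$ has trace at least $n$. It has type II by Lemma 4(ii). ∎

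On $E$, a large trace is not enough: we need an exact decomposition of the identity. A fixed-point argument supplies one.

**Lemma 6.** *For every $t,s,\Delta$ there is a decomposition*
$$I_E=K+A_1C_1+A_2C_2$$
*into $n\times n$ matrices with the following properties.*

*(i) $K$ has type I, and $A_1C_1$ has type II.*

*(ii) Each $C\in\{K,C_1,C_2\}$, viewed as a map $E\to\ell_2^n$, satisfies $\|C\|\le1$ and $\ell(C^*)\lesssim t$.*

*(iii) As maps $\ell_2^n\to E$, $\|A_1\|\le\sqrt{ns}/\Delta$ and $\ell(A_2)\le n/t$.*

*Proof.* Consider the compact convex sets of matrices
$$\mathcal A_1=\Big\{\frac n\Delta\,\mathbb E[x\otimes\xi_s]:x=x(\xi_s)\in B_E\Big\},\qquad \mathcal A_2=\{A:\ell(A:\ell_2^n\to E)\le n/t\}.$$
Their members satisfy (iii). For $\mathcal A_1$, this follows from $\mathbb E|\langle\xi_s,z\rangle|\le\sqrt{s/n}\,|z|$.

For $(A_1,A_2)\in\mathcal A_1\times\mathcal A_2$, put
$$K=(I+A_1A_1^{\mathsf T}+A_2A_2^{\mathsf T})^{-1}.$$
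Assign to $(A_1,A_2)$ the set
$$\operatorname*{argmax}_{A\in\mathcal A_1}\operatorname{tr}(KA)\ \times\ \operatorname*{argmax}_{A\in\mathcal A_2}\operatorname{tr}(K^{1/2}A).$$
This correspondence has closed graph and nonempty convex values. By Kakutani's theorem it has a fixed point $(A_1,A_2)$. Setting $C_i=A_i^{\mathsf T}K$ gives the decomposition of $I_E$.

The matrices $K^{1/2}$ and $K^{1/2}A_i$ are Euclidean contractions. Hence both maxima are at most $n$.

The first maximum equals $(n/\Delta)\,\mathbb E\|K\xi_s\|_*$, so $\mathbb E\|K\xi_s\|_*\le\Delta$. By (F2), the bound on the second gives $\ell((K^{1/2})^*)\lesssim t$.

Each of $K,C_1,C_2$ is $K^{1/2}$ multiplied on the left by a Euclidean contraction. This proves (ii), and (i) follows from Lemma 4. ∎

**Proposition 7.** *Suppose that $F$ has a $p$-block, where $1\le p\le\Lambda$, and put $t=\Lambda/p$. Then $s,\Delta$ can be chosen in Lemma 6 so that*
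$$\sqrt{ns}/\Delta\lesssim D\qquad\text{and}\qquad w_F(K+A_1C_1)\lesssim D.$$

*Proof.* By Lemma 3, it suffices to match each $R\in\{K,A_1C_1\}$ with an operator $R'$ from Lemma 5 and an integer $k$ such that
$$c_k(R)\,c_k(R')\lesssim k/\Lambda.\tag{8}$$

The spaces $E$ and $F$ carry the parameters $t$ and $p$. Call a space with the smaller parameter the *first* space, and write that parameter as $n^\varphi$. The *second* space then has parameter $n^{5/16-\varphi}$. We round $s$ and $k$ up to integers, which affects only constants.

If $\varphi\ge1/8$, both parameters are at most $n^{3/16}$. Take $s=\Delta=1$ on both spaces, and $k=n^{11/16}$. Both costs are $\lesssim n^{3/16}$, so (8) holds.

Suppose that $\varphi<1/8$. On the second space take $s=n^{1/2+\varphi}$ and $\Delta=n^{3/16}$. A type I operator there has $c_s\lesssim n^{3/16}$. For $k=n^\kappa$, a type II operator there has $c_k\lesssim n^e$, where
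$$e=\max\Big\{\tfrac18-\varphi,\ \ \tfrac{\kappa-\varphi}2-\tfrac18,\ \ \kappa+\tfrac\varphi2-\tfrac7{16}\Big\}.$$
Choose $k$ and the data on the first space as follows. The last two columns bound the costs, whichever type occurs on the first space.

| type on second space | $k$ | $(s,\Delta)$ on first space | first cost | second cost |
|---|---|---|---|---|
| I | $n^{1/2+\varphi}$ | $(1,1)$ | $n^\varphi$ | $n^{3/16}$ |
| II, $\varphi\le1/12$ | $n^{1/2}$ | $(1,1)$ | $n^\varphi$ | $n^{3/16-\varphi}$ |
| II, $\varphi>1/12$ | $n^{1/2-\varphi}$ | $(k,n^{1/16})$ | $n^{1/16}$ | $n^{1/8-\varphi}$ |

In the middle row, $e=\max\{\frac18-\frac\varphi2,\frac1{16}+\frac\varphi2\}\le\frac3{16}-\varphi$.

In the last row, $e=\max\{\frac18-\varphi,\frac1{16}-\frac\varphi2\}=\frac18-\varphi$. The first cost there is $\lesssim n^{1/16}+n^{-\varphi}$ for type I, and $\lesssim n^{-1/16}(n^\varphi+1+n^{1/4-3\varphi/2})$ for type II. Both are $\lesssim n^{1/16}$, because $1/12<\varphi<1/8$.

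In every row the product of the two listed costs is $k/\Lambda$, as (8) requires.

The choices are made in the following order. If $E$ is the second space, apply Lemma 6 first, and then apply Lemma 5 to $F$ separately for each of the two summands. If $F$ is the second space, apply Lemma 5 first, and then apply Lemma 6 with the data for the type obtained.

Finally, every choice above satisfies $\sqrt s/\Delta\lesssim n^{3/16}$. Hence $\sqrt{ns}/\Delta\lesssim D$. ∎

### 3.3 The Euclidean part

**Lemma 8.** *There are $p,q\in[1,\Lambda]$ with $pq\ge\Lambda$ such that:*

*(i) If $p<\Lambda$, then $F$ has a $p$-block. If $q<\Lambda$, then $F^*$ has a $q$-block.*

*(ii) For all $B:E\to\ell_2^m$ and $A:\ell_2^m\to E$,*
$$w_F(AB)\lesssim\big(\|A\|+\ell(A)/p\big)\big(\|B\|+\ell(B^*)/q\big).$$

*Proof.* Put $F$ in $\ell$-position, and let $h=\lfloor n/6\rfloor$. We first find $p,q$ satisfying (i), together with a Euclidean subspace $H$ of dimension at least $h$, such that
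$$\|P_H:F\to H\|\lesssim\sqrt n/p,\qquad \|\mathrm{id}:H\to F\|\lesssim\sqrt n/q.\tag{9}$$

Write the minimal-volume ellipsoid of $B_F$ as $LB_2^n$, with $L$ positive definite. Then $n^{-1/2}LB_2^n\subset B_F\subset LB_2^n$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $L$, and let $W_i$ be the span of the first $i$ eigenvectors. Let $p_i$ be the point of $[1,\Lambda]$ nearest to $\sqrt n/\lambda_i$. Three facts follow.

- If $H\perp W_i$, then $\|P_H:F\to H\|$ is at most $\lambda_i$. It is also $\lesssim\sqrt n$, by the $\ell$-position. Hence it is $\lesssim\sqrt n/p_i$.
- If $H\subset W_i$, then $\|\mathrm{id}:H\to F\|\le\sqrt n/\lambda_i$.
- If $i\ge h$ and $p_i<\Lambda$, then $F$ has a $p_i$-block. Indeed, $P_{W_i}$ commutes with $L$, so it remains an orthogonal projection in the Löwner coordinates $L^{-1}x$. In those coordinates, the $\ell$-norm of its adjoint is $\ell(L^{-1}P_{W_i}:\ell_2^n\to F^*)\lesssim\sqrt n/\lambda_i\le p_i$.

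Define $\lambda_i',W_i',q_i$ in the same way for $F^*$. Note that $\|\mathrm{id}:H\to F\|=\|P_H:F^*\to H\|$. There are three cases.

1. If $\lambda_{2h}\ge\Lambda$, take $H=W_{2h}\ominus W_h$, $p=p_h$ and $q=\Lambda$.
2. Otherwise, if $\lambda'_{2h}\ge\Lambda$, take $H=W'_{2h}\ominus W'_h$, $p=\Lambda$ and $q=q_h$.
3. Otherwise, take $H=(W_{2h}+W'_{2h})^\perp$, $p=p_{2h}$ and $q=q_{2h}$. Here $p,q\ge n^{3/16}$.

In each case $pq\ge\Lambda$, and both (i) and (9) hold.

For (ii), let $G:\ell_2^m\to H$ be a standard Gaussian matrix. Put $T=GB:E\to F$ and $S=AG^{\mathsf T}P_H:F\to E$. Then $\mathbb E\,ST=(\dim H)AB$. By (F3), (9) and the $\ell$-position,
$$(\mathbb E\|T\|^2)^{1/2}\lesssim\sqrt n\big(\|B\|+\ell(B^*)/q\big),\qquad (\mathbb E\|S\|^2)^{1/2}\lesssim\sqrt n\big(\|A\|+\ell(A)/p\big).$$
Since $w_F(\mathbb E\,ST)\le\mathbb E\|S\|\|T\|$, Cauchy–Schwarz finishes the proof. ∎

Fix these $p,q$, and put
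$$\alpha_1(A)=\|A\|,\qquad\alpha_2(A)=\ell(A)/p,\qquad\beta_1(B)=\|B\|,\qquad\beta_2(B)=\ell(B^*)/q.$$
Call an operator $R$ on $E$ **$(i,j)$-good** if it has a factorization $R=AB$ through a Euclidean space with $\alpha_i(A)\beta_j(B)\lesssim D$. After rescaling, both factors are $\lesssim\sqrt D$. Taking direct sums shows that the sum or difference of two $(i,j)$-good operators is $(i,j)$-good.

**Lemma 9.** *If $R$ is $(i,j)$-good for all four pairs $(i,j)$, then $w_F(R)\lesssim D$.*

*Proof.* We merge the four factorizations into one. Suppose that $R=A'B'=A''B''$. Define $A(x,y)=A'x+A''y$ on the direct sum of the two Euclidean spaces, and let $Q$ be the orthogonal projection onto $(\ker A)^\perp$.

Since $(B'z,-B''z)\in\ker A$, we may put $Bz=Q(B'z,0)=Q(0,B''z)$. Then $R=AB$, and for all $i,j$,
$$\alpha_i(A)\le\alpha_i(A')+\alpha_i(A''),\qquad \beta_j(B)\le\min\{\beta_j(B'),\beta_j(B'')\}.$$
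Applying this construction to adjoints gives a second operation, with a minimum for the $\alpha_i$ and a sum for the $\beta_j$.

For each $i$, apply the first operation to the rescaled $(i,1)$ and $(i,2)$ factorizations. The result has $\alpha_i,\beta_1,\beta_2\lesssim\sqrt D$. Apply the second operation to these two results. All four quantities are then $\lesssim\sqrt D$, and Lemma 8(ii) applies. ∎

### 3.4 Conclusion

The identity $I=I_E$ is $(1,1)$-good by (F1). It is $(2,2)$-good by (F2), because $n/(pq)\le D$.

**Claim.** *There is an operator $\Pi$ on $E$ with $w_F(\Pi)\lesssim D$ such that $\Pi$ is $(1,1)$- and $(1,2)$-good, while $I-\Pi$ is $(2,1)$- and $(2,2)$-good.*

If $p=\Lambda$, take $\Pi=0$. In Löwner position, $\ell(\mathrm{id}:\ell_2^n\to E)\le n$ and $\|\mathrm{id}:E\to\ell_2^n\|\le1$. So $I$ is $(2,1)$-good, as required.

If $p<\Lambda$, take $\Pi=K+A_1C_1$ from Proposition 7, so that $I-\Pi=A_2C_2$. Since $t=\Lambda/p\le q$, Lemma 6(ii) gives $\beta_1,\beta_2\lesssim1$ for each of $K,C_1,C_2$. The corresponding left factors satisfy
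$$\alpha_1(\mathrm{id})\le\sqrt n,\qquad \alpha_1(A_1)\lesssim D,\qquad \alpha_2(A_2)\le n/(tp)=D.$$
This proves the claim.

Apply the same argument to $E^*,F^*$, with $p$ and $q$ exchanged, and take adjoints. We obtain an operator $\Pi'$ on $E$ with $w_F(\Pi')\lesssim D$. It is $(1,1)$- and $(2,1)$-good, while $I-\Pi'$ is $(1,2)$- and $(2,2)$-good.

The remainder $R=I-\Pi-\Pi'$ is good for all four pairs:

- for $(1,1)$, use $R=I-\Pi-\Pi'$;
- for $(1,2)$, use $R=(I-\Pi')-\Pi$;
- for $(2,1)$, use $R=(I-\Pi)-\Pi'$;
- for $(2,2)$, use $R=(I-\Pi)+(I-\Pi')-I$.

Lemma 9 gives $w_F(R)\lesssim D$. Therefore
$$w_F(I_E)\le w_F(\Pi)+w_F(\Pi')+w_F(R)\lesssim n^{11/16}.$$
This proves Theorem B. ∎

## References

1. G. Aubrun, L. Lami, C. Palazuelos, S. J. Szarek, A. Winter, *Universal gaps for XOR games from estimates on tensor norm ratios*, Comm. Math. Phys. 375 (2020), 679–724.
2. R. Baraniuk, M. Davenport, R. DeVore, M. Wakin, *A simple proof of the restricted isometry property for random matrices*, Constr. Approx. 28 (2008), 253–263.
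3. Y. Benyamini, Y. Gordon, *Random factorization of operators between Banach spaces*, J. Analyse Math. 39 (1981), 45–74.
4. J. van Dobben de Bruyn, *Tensor products of convex cones*, arXiv preprint (2020), version of 6 December 2022.
5. E. D. Gluskin, *The diameter of the Minkowski compactum is roughly equal to n*, Funct. Anal. Appl. 15 (1981).
6. M. Lassak, S. J. Szarek, *Banach–Mazur distance and related methods of comparing convex bodies*, arXiv:2611.21947.
7. M. Ledoux, M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
8. D. Núñez-Alarcón, D. M. Pellegrino, J. S. dos Santos, *The phase diagram of injective-to-projective tensor distortion*, arXiv:2609.04469.
9. G. Pisier, *The Volume of Convex Bodies and Banach Space Geometry*, Cambridge University Press, 1989.
10. M. Rudelson, *Estimates of the weak distance between finite-dimensional Banach spaces*, Israel J. Math. 89 (1995), 189–204.
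11. S. J. Szarek, N. Tomczak-Jaegermann, *On the nontrivial projection problem*, Adv. Math. 221 (2009), 331–342.
12. N. Tomczak-Jaegermann, *The weak distance between finite-dimensional Banach spaces*, Math. Nachr. 119 (1984), 291–307.
13. N. Tomczak-Jaegermann, *Banach–Mazur Distances and Finite-Dimensional Operator Ideals*, Longman, 1989.
14. J. A. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012), 389–434.
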